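\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Full dimensional tori for NLW in any dimension]{Full dimensional invariant tori for the nonlinear wave equation in any space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\pp}{\mathsf p}
\newcommand{\jj}{\mathsf j}
\newcommand{\br}{\mathbf r}
\newcommand{\bt}{\mathbf t}

\begin{document}

\begin{abstract}
We show that the nonlinear wave equation on a rectangular box of any dimension $d\geq2$ has linearly stable full dimensional invariant tori, for a dense set of bounded Fourier multipliers. Every mode is excited, and the amplitudes decay only like a power of the wave number. The proof carries an idea of Cong and Yuan \cite{CY} from the interval to spectra whose differences are dense.
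\end{abstract}

\maketitle

\section{Introduction and main result}

Let $d\geq2$ and $Q=[0,L_1]\times\dots\times[0,L_d]$, with arbitrary side lengths. We study the nonlinear wave equation (NLW)
\begin{equation}\label{nlw}
u_{tt}=\Delta u-V*u-f(u),\qquad x\in Q,\qquad u|_{\partial Q}=0 .
\end{equation}
Here $f$ is odd and real analytic near $0$, with $f'(0)=0$; the model case is $f(u)=u^3$. The Dirichlet eigenfunctions and eigenvalues are
\[
\phi_n=\prod_{i=1}^d\sin\frac{\pi n_ix_i}{L_i},\qquad \Lambda_n=\sum_{i=1}^d\frac{\pi^2n_i^2}{L_i^2},\qquad n\in\N=\{1,2,\dots\}^d,
\]
and $V*\phi_n=V_n\phi_n$ for a bounded real sequence $(V_n)$. We write $u=\sum u_n\phi_n$.

We first introduce some notation. Let $\ZZ$ be the group of finitely supported integer sequences $\ell=(\ell_n)_{n\in\N}$, with unit vectors $e_n$, and let $|\ell|_1=\sum|\ell_n|$. The letters $a=(n,\pm)$ and $b=(n',\pm)$ denote modes with a sign, and $e_{(n,\pm)}=\pm e_n$.

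\begin{defn}
A \emph{length} is a function $v:\ZZ\to[0,\infty)$ with $v(0)=0$, $v(-\ell)=v(\ell)$ and $v(\ell+\ell')\leq v(\ell)+v(\ell')$.
\end{defn}

Given large numbers $s$ and $N_0$, put for $k\geq0$
\[
N_{k+1}=N_k^{1.1},\quad \N_k=\{n\in\N:|n|\leq N_k\},\quad H_k=N_{k+1}^2,\quad \delta_k=N_k^{-s},\quad \eta_k=\delta_k^{0.01}.
\]

\begin{defn}[Nonresonant conditions]\label{nonres}
A sequence $\omega=(\omega_n)_{n\in\N}$ is \emph{nonresonant} if there are lengths $v_0\geq v_1\geq\cdots$ with
\begin{equation}\label{vbounds}
v_k(\ell)\geq2|\ell|_1,\qquad v_0(e_n)\leq10^5d\ln(2|n|),
\end{equation}
that have the following property. Let $k\geq0$, let $\ell$ be supported in $\N_{k+1}$, and let
\[
\nu=\ell-e_a\ \text{ with }|n|\leq H_k,\qquad\text{or}\qquad \nu=\ell-e_a+e_b\ \text{ with }|n-n'|\leq H_k .
\]
If $\nu\neq0$, then
\begin{equation}\label{NR}
|n|\,|\omega\cdot\nu|\geq\eta_k\qquad\text{or}\qquad \ee^{v_{k+1}(\ell)}\leq\delta_k\,\ee^{v_k(\ell)} .
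\end{equation}
\end{defn}

\begin{rem}\label{indep}
A nonresonant $\omega$ is rationally independent. Indeed, if $\omega\cdot\nu=0$ and $\nu\neq0$, then $\ell=\nu+e_a$ satisfies the second alternative in \eqref{NR} for all large $k$. This contradicts $v_k\geq0$.
\end{rem}

We prove the following.

\begin{thm}\label{main}
For every $d\geq2$ there is $s_0$ with the following property. Let $s\geq s_0$, $\gamma>0$ and $V^*\in[0,1]^{\N}$. There is a rationally independent sequence $\omega$, with $|\omega_n^2-\Lambda_n-V_n^*|\leq\gamma$, such that for all sufficiently small $\epsilon>0$ one can find $V$ with $\sup_n|V_n-V_n^*|\leq\gamma$ for which \eqref{nlw} has an invariant torus $\mathcal E\subset H_0^1(Q)\times L^2(Q)$ with these properties.
\begin{enumerate}
\item $\mathcal E$ is full dimensional. It is the image of a continuous embedding of $\mathbb T^{\N}$, and at each of its points
\[
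\epsilon|n|^{-s}\leq\big(u_n^2+\omega_n^{-2}\dot u_n^2\big)^{1/2}\leq3\epsilon|n|^{-s}\qquad\text{for all }n\in\N .
\]
\item The flow on $\mathcal E$ is $\varphi\mapsto\varphi+\omega t$. Its orbits are classical almost periodic solutions.
\item $\mathcal E$ is linearly stable. The equation linearized along any of its orbits is reducible, and the propagator has norm at most $C(1+|t|)$ in $H_0^1\times L^2$.
\end{enumerate}
\end{thm}

\begin{rem}
By (1), the actions satisfy $I_n\asymp\epsilon^2|n|^{1-2s}$. The linear growth in (3) is the usual shear along a KAM torus. As in \cite{B05,CY}, the multiplier depends on the torus.

Our frequencies form a dense set, but we do not claim that it has positive product measure. In a cube, independent uniform $V_n$ almost surely make $\omega_n=\sqrt{\Lambda_n+V_n}$ violate \eqref{NR} with $\ell=0$. To see this, apply the Borel--Cantelli lemma to the pairs $n=(j,j+1,1,\dots,1)$, $n'=(j+1,j,1,\dots,1)$. Section \ref{sec:measure} uses a different probability measure.
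\end{rem}

For $d\geq2$, KAM theory for wave equations has mostly dealt with tori of finite dimension. Quasi-periodic solutions on $\mathbb T^d$ were constructed by Bourgain \cite{Bbook} and by Berti and Bolle \cite{BB}, using a multiscale analysis that does not give linear stability. Reducible tori were obtained by Eliasson and Kuksin \cite{EK} for the nonlinear Schr\"odinger equation (NLS), and by Gr\'ebert and Paturel \cite{GP} for the Klein--Gordon equation on spheres. In both cases the spectrum consists of separated clusters. Montalto \cite{Mon} reduced linear wave equations on $\mathbb T^d$ with a perturbation of special form.

Tori of infinite dimension were first built by adding modes successively, with extremely small amplitudes. See Bourgain \cite{B96}, P\"oschel \cite{P02}, and Niu and Geng \cite{NG} for beam equations in higher dimension. Bourgain \cite{B05} then obtained full dimensional tori with Gevrey decay for NLS on the circle. His theorem was extended in \cite{CLSY,BMP21,BCGP}, and Cong \cite{Cong} reached the decay $\exp(-\ln^\sigma|n|)$, $\sigma>2$. The tori of finite smoothness in \cite{BMP23} have a sparse set of excited modes. For NLS without external parameters, see \cite{BGR,BP}. Cong and Yuan \cite{CY} constructed full dimensional tori with Gevrey decay for NLW on an interval. This leaves the following question.

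\vskip6pt
\emph{Does the nonlinear wave equation have full dimensional invariant tori in space dimension $d\geq2$?}
\vskip6pt

We know of no construction in the literature on a box or a flat torus, at any rate of decay. Theorem \ref{main} answers the question for \eqref{nlw}. It also reaches the power law decay proposed by Kuksin \cite[Problem 7.1]{K04}, which goes beyond the rates just quoted; see \cite{TL,WY} for recent accounts of that problem.

Our starting point is the way in which \cite{CY} deals with the linear growth of the frequencies. It imposes a lower bound on the divisors that does not involve the two largest indices. It also uses a norm that records the gain of one derivative in the nonlinearity, so that a bounded multiplier can freeze all the frequencies. The lower bound is available because $\omega_n-n\to0$.

For $d\geq2$ this fails: as $n\to\infty$ with $p\neq0$ fixed, the limit points of $\omega_{n+p}-\omega_n$ fill an interval. We therefore combine the two ingredients of \cite{CY}. In \eqref{NR} it is the product $|n|\,|\omega\cdot\nu|$ that is bounded below independently of the two largest indices, and the gain of one derivative pays for the factor $|n|$. Three difficulties follow.

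First, a bounded multiplier moves $\omega_n$ by $O(1/|n|)$, which is the same order as the required bound. The probabilities of the resonances are then not summable in $n$. So we place the intermediate frequencies on randomly dilated lattices, and choose the very high ones one at a time.

Second, the resulting changes of variables are not smoothing, and composing them with changes of the angles would destroy the gain of one derivative. So we never change the angles. We correct a parametrization of the torus and a frame for its linearized equation together.

Third, power law decay leaves no room for a loss of regularity at each step. We lower the weight of a harmonic only when it contains a resonance. This is the second alternative in \eqref{NR}.

Several other tools are borrowed. Modes are added successively as in \cite{B96,P02}, here a whole shell at a time. Counterterms and the use of reversibility go back to Moser \cite{Mos}. Differentiating the invariance equation is standard in the parametrization method \cite{LGJV}. The sums of small powers in Lemma \ref{lengths} are in the spirit of the fractional moments of \cite{AM,DGHP}. No theorem from these papers is needed below.

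\section{KAM Theorem}

\subsection{Some notations and the norms}

In this section $\omega$ is nonresonant and $C_0^{-1}|n|\leq\omega_n\leq C_0|n|$. Constants $C$ may depend on $d,s,C_0$, but not on $k$ or $N_0$.

At step $k$ we write $X\preceq Y$ if $X\leq CN_{k+1}^{c}Y$, where $c$ depends \emph{only on $d$}. Finitely many exponents $c$ occur, and $N_{k+1}=\delta_k^{-1.1/s}$. We fix $s_0=s_0(d)\geq1000d$, and then take $N_0$ large, so that
\begin{equation}\label{loss}
X\preceq Y\quad\Longrightarrow\quad X\leq\delta_k^{-10^{-5}}Y .
\end{equation}
For example, \eqref{vbounds} gives $\ee^{v_0(e_n)}\preceq1$ for $n\in\N_{k+1}$.

A \emph{function} is a series $g(\varphi)=\sum_{\ell\in\ZZ}\hat g(\ell)\ee^{\ii\ell\cdot\varphi}$ with real coefficients. \emph{Vectors} $z=(z_a)$ and \emph{matrices} $A=(A_{ab})$ have functions as entries. They are \emph{of level $k$} if they depend only on the angles $\varphi_n$, $n\in\N_k$.

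\begin{defn}
Let $\theta_k(p)=(1+|p|/N_k)^s\ee^{|p|/N_{k+1}}$ for $p\in\mathbb Z^d$, and let $\D=\operatorname{diag}(2\omega_n)$. Put
\[
|g|_k=\sum_\ell|\hat g(\ell)|\ee^{v_k(\ell)},\qquad \|z\|_k=\sum_a\theta_k(n)|z_a|_k,
\]
\[
\|A\|_k=\max\Big\{\sup_a\sum_b\theta_k(n-n')|A_{ab}|_k,\ \sup_b\sum_a\theta_k(n-n')|A_{ab}|_k\Big\},
\]
\[
\|A\|_k^+=\max\{\|A\|_k,\|\D A\D^{-1}\|_k\},\qquad \|A\|_k^-=\|\D A\|_k .
\]
The index $*$ in place of $k$ means that $v_k(\ell)$ is replaced by $|\ell|_1$ and $\theta_k$ by $1$. We use the same norms for sequences and matrices indexed by $\N$.
\end{defn}

All weights are submultiplicative. Hence $|\cdot|_k$, $\|\cdot\|_k$ and $\|\cdot\|_k^+$ are Banach algebra norms on functions and matrices, and
\[
\|Az\|_k\leq\|A\|_k\|z\|_k,\qquad \|ABA'\|_k^-\leq\|A\|_k^+\|B\|_k^-\|A'\|_k,\qquad \|B\|_k^+\leq C\|B\|_k^- .
\]
The norms decrease with $k$ and dominate those with index $*$. If $\partial_n=-\ii\,\partial/\partial\varphi_n$, then $\|\partial_nX\|_*\leq\|X\|_k$ by \eqref{vbounds}.

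Define $(\pp z)_n=z_{n,+}+z_{n,-}$ and $(\jj q)_{n,\pm}=\pm q_n$. Let
\[
\Omega=\operatorname{diag}(\omega\cdot e_a),\qquad \LL=\sum_n\omega_n\partial_n-\Omega .
\]
We look for a vector $z$ and a bounded real sequence $\lambda$, acting diagonally, with
\begin{equation}\label{eqF}
\FF(z,\lambda):=\LL z-\D^{-1}\jj\big(\lambda\,\pp z+G(\pp z)\big)=0 .
\end{equation}
Here $G$ is a holomorphic map from a ball of $\ell^1(\N)$ to $\ell^1(\N)$, with real Taylor coefficients, applied pointwise in $\varphi$. The derivative of $\FF$ in $z$ is $\LL-P(z,\lambda)$, where
\[
P(z,\lambda)=\D^{-1}\jj\big(\lambda+G'(\pp z)\big)\pp .
\]
During the iteration, identities involving $\LL$ are identities of operators on rapidly decreasing vectors that are smooth in finitely many angles.

\emph{Parity.} Let $(Sz)_{n,\pm}(\varphi)=z_{n,\mp}(-\varphi)$. A vector is \emph{even} if $Sz=z$ and \emph{odd} if $Sz=-z$. An operator is even if it commutes with $S$ and odd if it anticommutes with $S$. The operator $\LL$ is odd, and $\FF(Sz,\lambda)=-S\FF(z,\lambda)$. So $\FF(z,\lambda)$ and $P(z,\lambda)$ are odd when $z$ is even.

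\emph{Resonant terms.} To a coefficient $\hat z_a(\ell)$ we attach $\nu=\ell-e_a$, and to $\hat A_{ab}(\ell)$ we attach $\nu=\ell-e_a+e_b$. The maps $z\mapsto\LL z$ and $A\mapsto[\LL,A]$ multiply each coefficient by $\omega\cdot\nu$. The \emph{resonant part} $[X]$ of a vector or matrix consists of the terms with $\nu=0$. Multiplication by a resonant matrix does not change $\nu$.

Let $\br_n$ and $\bt_n$ be the vectors supported at the mode $n$ with components
\[
\br_n=(\ee^{\ii\varphi_n},\ee^{-\ii\varphi_n}),\qquad \bt_n=\partial_n\br_n=(\ee^{\ii\varphi_n},-\ee^{-\ii\varphi_n}).
\]
The even resonant vectors are the combinations of the $\br_n$, and the odd ones are the combinations of the $\bt_n$.

A \emph{twist of level $k$} is an odd resonant matrix $T$, supported in $n,n'\in\N_k$, with $T\bt_n=0$ for all $n$. It commutes with $\LL$. It maps each $\br_n$ to a combination of the $\bt_{n'}$, so $T^2=0$.

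Finally, with $\N_{-1}=\emptyset$, let
\[
w_n=|n|^{-s},\qquad \zeta^{(k)}=\sum_{n\in\N_k\setminus\N_{k-1}}w_n\br_n,\qquad \rho=\|\zeta^{(0)}\|_0+1 .
\]
Note that $n\in\N_k$ if and only if $w_n\geq\delta_k$.

\begin{thm}\label{kam}
Let $s\geq s_0$, and let $N_0$ be large in terms of $d,s,C_0$. Suppose that for $k\in\{0,1,\dots\}\cup\{*\}$ and $\|q\|_k,\|\tilde q\|_k\leq\rho$,
\begin{equation}\label{hypG}
\|G(q)\|_k+\|G'(q)\|_k\leq\delta_0^3,\qquad \|G'(q)-G'(\tilde q)\|_k\leq\|q-\tilde q\|_k .
\end{equation}
Then there are an even vector $z$ and a real sequence $\lambda$ that solve \eqref{eqF} coefficient by coefficient, with
\begin{equation}\label{concl1}
\|\lambda\|_\infty\leq\delta_0^{1/4},\qquad |z_a-w_n\ee^{\ii e_a\cdot\varphi}|_*\leq\delta_0^{1/4}w_n\quad\text{for all }a .
\end{equation}
Moreover, there are a matrix $M$ and a resonant matrix $T$ with
\begin{equation}\label{concl2}
[\LL,M]=P(z,\lambda)M-MT,\qquad T^2=0,\qquad \|M-1\|_*^++\|T\|_*^+\leq\delta_0^{1/4}.
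\end{equation}
\end{thm}

\subsection{Derivation of homological equations}

We start from $z^{(0)}=\zeta^{(0)}$, $\lambda^{(0)}=0$, $M_0=1$, $T_0=0$, and prove the following statement by induction.

\medskip
$(\mathrm S_k)$ For $0\leq i\leq k$ there are a real sequence $\lambda^{(i)}$ and, all of level $i$, an even vector $z^{(i)}$, an even matrix $M_i$, a twist $T_i$ and an odd matrix $R_i$, such that
\begin{gather}
\|\FF(z^{(i)},\lambda^{(i)})\|_i\leq\delta_i^2,\label{S1}\\
\big(\LL-P(z^{(i)},\lambda^{(i)})\big)M_i=M_i(\LL-T_i-R_i),\qquad \|R_i\|_i^-\leq\delta_i,\label{S2}
\end{gather}
and, for $i\geq1$,
\begin{gather}
z^{(i)}=z^{(i-1)}+M_{i-1}\zeta^{(i)}+y^{(i)},\qquad \|y^{(i)}\|_i\leq\delta_i^{3/2},\label{S3}\\
\|M_i-M_{i-1}\|_i^++\|T_i-T_{i-1}\|_i^-+\|\lambda^{(i)}-\lambda^{(i-1)}\|_\infty\leq\delta_i^{1/2}.\label{S4}
\end{gather}

Assume $(\mathrm S_k)$. Until Subsection \ref{sec:iter} we omit the index $k$ from $z,\lambda,M,T,R,\delta,\eta,H$, and we mark objects of the next step by a subscript $+$. Thus $\delta_+=\delta^{1.1}$. By \eqref{S4},
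\begin{equation}\label{near1}
\|M^{\pm1}-1\|_k^++\|T\|_k^++\|\lambda\|_\infty\leq C\delta_0^{1/2}.
\end{equation}

For $n\in\N_{k+1}\setminus\N_k$ we have $w_n\theta_k(n)\leq2^s\ee\,\delta$. So $\zeta=\zeta^{(k+1)}$ satisfies $\|\zeta\|_k\preceq\delta$. Together with \eqref{S3} and \eqref{hbound} below, this keeps every argument of $G$ in the ball where \eqref{hypG} holds.

We first excite the next shell of modes. Put
\[
z'=z+M\zeta,\qquad E'=\FF(z',\lambda),\qquad R'=R+M^{-1}\big(P(z',\lambda)-P(z,\lambda)\big)M .
\]
Since $\LL\zeta=T\zeta=0$, \eqref{S2} gives $(\LL-P(z,\lambda))M\zeta=-MR\zeta$. By Taylor's formula and \eqref{hypG},
\begin{equation}\label{prime}
\|E'\|_k\preceq\delta^2,\qquad \|R'\|_k^-\preceq\delta,\qquad (\LL-P(z',\lambda))M=M(\LL-T-R').
\end{equation}

We look for the new objects in the form
\[
z_+=z'+Mh,\qquad \lambda_+=\lambda+\lambda',\qquad M_+=M(1+F).
\]
The terms to be removed are the odd vector and the odd matrix
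\begin{equation}\label{gX}
g=M^{-1}\big(\D^{-1}\jj\lambda'\pp z'-E'\big),\qquad X=R'+M^{-1}\D^{-1}\jj\lambda'\pp M .
\end{equation}

We split every vector or matrix $Y$ of level $k+1$ as
\[
Y=[Y]+Y^\sharp+Y^\flat .
\]
The part $Y^\sharp$ contains the terms with $|n|\,|\omega\cdot\nu|\geq\eta$ that also satisfy $|n|\leq H$ (for a vector) or $|n-n'|\leq H$ (for a matrix). The splitting preserves parity. The homological equations are
\begin{equation}\label{hom}
(\LL-T)h=g^\sharp,\qquad [\LL-T,F]=X^\sharp ,
\end{equation}
and $\lambda'$ is determined by
\begin{equation}\label{freeze}
[g]=0,\qquad \hat X_{aa}(0)=0\quad\text{for }n\notin\N_{k+1}.
\end{equation}
The first condition fixes the frequencies of the excited modes. The second fixes those of all the other modes.

\subsection{The solvability of the homological equations}

\begin{lem}\label{counter}
There is a real sequence $\lambda'$ satisfying \eqref{freeze}, and
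\[
\|\lambda'\|_\infty\preceq\delta^{0.9},\qquad \|X\|_k^-\preceq\delta^{0.9},\qquad \|g\|_k\preceq\delta^{1.9}.
\]
\end{lem}

\begin{proof}
By parity it suffices to treat $a=(n,+)$. Let $\bar w_n=\max\{w_n,\delta_+\}$, $\chi_n=\bar w_n\lambda_n'$ and $\tilde M=\D M^{-1}\D^{-1}$. Define a linear map $\mathcal J$ on $\ell^\infty(\N,\mathbb R)$ by
\[
(\mathcal J\chi)_n=
\begin{cases}
\big(\tilde M\jj\lambda'\pp z'\big)_a^{\wedge}(e_n),& n\in\N_{k+1},\\[2pt]
\delta_+\big(\tilde M\jj\lambda'\pp M\big)_{aa}^{\wedge}(0),& n\notin\N_{k+1}.
\end{cases}
\]
Then \eqref{freeze} says that $(\mathcal J\chi)_n$ equals $(\D M^{-1}E')_a^\wedge(e_n)$ in the first case, and $-\delta_+(\D R')_{aa}^\wedge(0)$ in the second. By \eqref{prime}, these numbers are $\preceq\delta^2$ in absolute value.

We claim that $\|\mathcal J-1\|\leq C\delta_0^{1/4}$. By Lemma \ref{shape}(i), for every $j\in\N$,
\[
\big|\lambda_j'(\pp z')_j-2\chi_j\mathbf 1_{\N_{k+1}}(j)\cos\varphi_j\big|_*\leq2\delta_0^{1/4}|\chi_j| .
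\]
With the bound \eqref{near1} on the row sums of $\tilde M-1$, this proves the claim for the rows $n\in\N_{k+1}$. For the other rows, use \eqref{near1} together with $\delta_+\|\lambda'\|_\infty\leq\|\chi\|_\infty$ and $\delta_+(\jj\lambda'\pp)_{aa}=\chi_n$.

Hence there is a solution with $\|\chi\|_\infty\preceq\delta^2$. This gives $\|\lambda'\|_\infty\preceq\delta^2/\delta_+=\delta^{0.9}$, and the bound on $X$ follows.

Treating $j\in\N_k$ and $j\notin\N_k$ separately, one finds
\[
\frac{\theta_k(j)}{\bar w_j}\leq2^s\,\frac{\delta}{\delta_+}\,\frac{\ee^{|j|/N_{k+1}}}{w_j}.
\]
So Lemma \ref{shape}(ii) gives $\|\lambda'\pp z'\|_k\preceq\delta^{-0.1}\|\chi\|_\infty$. This proves the bound on $g$.
\end{proof}

\begin{lem}\label{solve}
One has
\begin{equation}\label{flat}
\|g^\flat\|_{k+1}\leq\delta\|g\|_k,\qquad \|X^\flat\|_{k+1}^-\leq\delta\|X\|_k^- .
\end{equation}
The equations \eqref{hom} have even solutions of level $k+1$, with
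\begin{equation}\label{hbound}
\|h\|_k\preceq\delta^{1.88},\qquad \|F\|_k^+\preceq\delta^{0.87}.
\end{equation}
\end{lem}

\begin{proof}
If $|p|>H$, then $\theta_{k+1}(p)\leq\ee^{-N_{k+1}/2}\theta_k(p)\leq\delta\theta_k(p)$. Every other term of $g^\flat$ or $X^\flat$ has $\nu\neq0$ and $|n|\,|\omega\cdot\nu|<\eta$, so it gains the factor $\delta$ by \eqref{NR}. This proves \eqref{flat}.

Let $J$ divide each coefficient by $\omega\cdot\nu$. This operation reverses parity. Since $T$ commutes with $\LL$ and $T^2=0$, the even vector
\[
h=Jg^\sharp+TJ^2g^\sharp
\]
solves the first equation. Its divisors are at least $\eta/H$, so $\|h\|_k\preceq\eta^{-2}\|g\|_k$.

Let $X_1$ be the part of $X^\sharp$ with $n\in\N_k$ or $n'\in\N_k$. Then $[T,JX^\sharp]=[T,JX_1]$. Also, the third power of $[T,\cdot\,]$ vanishes. Therefore the even matrix
\[
F=JX^\sharp+[T,J^2X_1]+[T,[T,J^3X_1]]
\]
solves the second equation.

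The divisors in the row $n$ of $X^\sharp$ are at least $\eta/|n|$. Hence
\[
\|JX^\sharp\|_k\leq C\eta^{-1}\|X\|_k^- ,
\]
which is where the gain of one derivative is spent. In $X_1$ we have $|n|,|n'|\leq2H$, so the other two terms are $\preceq\eta^{-3}\|X\|_k^-$.

Finally, $F$ is supported in $|n-n'|\leq4H$, where $\omega_n/\omega_{n'}\leq CH$. Thus $\|F\|_k^+\preceq\|F\|_k$.
\end{proof}

\subsection{The new perturbation and the new normal form}

Let $y=Mh$. By \eqref{prime}--\eqref{freeze},
\[
E_+:=\FF(z_+,\lambda_+)=-Mg^\flat-MR'h-\D^{-1}\jj\big(\lambda'\pp y+G_2\big),
\]
where $G_2=G(\pp z_+)-G(\pp z')-G'(\pp z')\pp y$ satisfies $\|G_2\|_k\leq\|y\|_k^2$. Lemmas \ref{counter} and \ref{solve} give
\begin{equation}\label{Eplus}
\|E_+\|_{k+1}\preceq\delta^{2.78},\qquad \|y\|_{k+1}\leq\delta_+^{3/2}.
\end{equation}

Next let $X'=M^{-1}(P(z_+,\lambda_+)-P(z',\lambda_+))M$. Then $\|X'\|_k^-\preceq\delta^{1.88}$ and
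\[
(\LL-P(z_+,\lambda_+))M=M(\LL-T-X-X').
\]
Multiplying on the right by $1+F$ and using \eqref{hom}, we obtain
\begin{equation}\label{conj}
(\LL-P(z_+,\lambda_+))M_+=M_+\big(\LL-T-[X]-\tilde R\big),
\end{equation}
where
\begin{equation}\label{Rtilde}
\tilde R=(1+F)^{-1}\big(X^\flat+XF-F[X]+X'(1+F)\big),\qquad \|\tilde R\|_{k+1}^-\preceq\delta^{1.77}.
\end{equation}

It remains to examine $[X]$. A resonant term has $\ell=e_a-e_b$, and $\ell$ is supported in $\N_{k+1}$. If $n$ or $n'$ lies outside $\N_{k+1}$, this forces $a=b$, and then the term vanishes by \eqref{freeze}. So $[X]$ is supported in $n,n'\in\N_{k+1}$.

Let $\Pi$ be the block diagonal matrix with blocks
\[
\frac12\begin{pmatrix}1&\ee^{2\ii\varphi_n}\\ \ee^{-2\ii\varphi_n}&1\end{pmatrix}\quad\text{for }n\in\N_{k+1},
\]
and zero blocks otherwise. It is even and resonant, and $\|\Pi\|_k\preceq1$. For $n\in\N_{k+1}$ we have $\Pi\br_n=\br_n$ and $\Pi\bt_n=0$. Put
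\[
T_+=T+[X]\Pi,\qquad W=[X](1-\Pi),\qquad R_+=W+\tilde R .
\]
Then $T_+$ is a twist of level $k+1$, and
\begin{equation}\label{Tplus}
\|T_+-T\|_k^-\preceq\delta^{0.9}.
\end{equation}
The same bound holds for $W$, but it is too weak. The invariance of \eqref{eqF} under translations of $\varphi$ improves it.

\begin{lem}\label{ward}
One has $\|R_+\|_{k+1}^-\preceq\delta^{1.68}$.
\end{lem}

\begin{proof}
For $n\in\N_{k+1}$, let $Y_n=w_n^{-1}M_+^{-1}\partial_nz_+$. This is an odd vector of level $k+1$. By Lemma \ref{shape}(iii), \eqref{near1} and \eqref{hbound}, we have $\|Y_n-\bt_n\|_*\leq C\delta_0^{1/4}$. Hence
\begin{equation}\label{Yn}
[Y_n]=\bt_n+\sum_{j\in\N_{k+1}}c_{jn}\bt_j,\qquad \sum_j|c_{jn}|\leq\tfrac12 .
\end{equation}

Apply $\partial_n$ to the identity $\FF(z_+,\lambda_+)=E_+$ and use \eqref{conj}. This gives
\[
(\LL-T_+-W)Y_n=\tilde RY_n+w_n^{-1}M_+^{-1}\partial_nE_+ .
\]
Take resonant parts. We have $[\LL Y_n]=0$, and $T_+[Y_n]=0$ by \eqref{Yn}. Since $w_n\geq\delta^{1.1}$, \eqref{Eplus} and \eqref{Rtilde} give
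\[
\|W[Y_n]\|_*\preceq\delta^{1.68}.
\]
By \eqref{Yn} again, $\max_n\|W\bt_n\|_*\leq2\max_n\|W[Y_n]\|_*$.

As $W\br_n=0$, every coefficient of $W$ is therefore $\preceq\delta^{1.68}$. The number of these coefficients and their weights in $\|\cdot\|_{k+1}^-$ are $\preceq1$. Together with \eqref{Rtilde}, this proves the lemma.
\end{proof}

\subsection{Iteration and Convergence}\label{sec:iter}

\begin{lem}
The statement $(\mathrm S_k)$ holds for every $k\geq0$.
\end{lem}

\begin{proof}
For $k=0$ we have $\LL\zeta^{(0)}=0$ and $R_0=P(\zeta^{(0)},0)$. So \eqref{S1} and \eqref{S2} follow from \eqref{hypG}.

Assume $(\mathrm S_k)$, and recall \eqref{loss}. At step $k+1$, \eqref{S1} and \eqref{S3} follow from \eqref{Eplus}, because $\delta_+^2=\delta^{2.2}$. Next, \eqref{S2} follows from \eqref{conj} and Lemma \ref{ward}. Finally, \eqref{S4} follows from Lemma \ref{counter}, \eqref{hbound} and \eqref{Tplus}, because $\delta_+^{1/2}=\delta^{0.55}$.
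\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
By \eqref{S3} and \eqref{S4}, the vectors $z^{(k)}$ converge in $\|\cdot\|_*$, the sequences $\lambda^{(k)}$ in $\ell^\infty$, and the matrices $M_k,T_k$ in $\|\cdot\|_*^+$. Call the limits $z,\lambda,M,T$.

The bounds in \eqref{concl1} and \eqref{concl2} follow from \eqref{near1} and Lemma \ref{shape}(i). The matrix $T$ is resonant and $T^2=0$, since this holds for each $T_k$.

By \eqref{hypG}, $G(\pp z^{(k)})$ and $P_k=P(z^{(k)},\lambda^{(k)})$ converge in $\|\cdot\|_*$ to $G(\pp z)$ and $P(z,\lambda)$. Write \eqref{S2} as $[\LL,M_k]=P_kM_k-M_k(T_k+R_k)$. Passing to the limit in each coefficient of this identity and of \eqref{S1} completes the proof.
\end{proof}

\section{Application to the nonlinear wave equation}

We prove Theorem \ref{main}. Let $\omega_n^*=\sqrt{\Lambda_n+V_n^*}$. For large $N_0$, Lemma \ref{exist} gives a nonresonant $\omega$ with
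\[
0\leq\omega_n-\omega_n^*\leq\delta_0^{1/200}|n|^{-1}.
\]
The constant $C_0$ depends only on the box, and $\omega$ is rationally independent by Remark \ref{indep}.

Substitute $u=\epsilon\sum q_n\phi_n$ and $V_n=\omega_n^2+\lambda_n-\Lambda_n$ in \eqref{nlw}. The equation becomes
\begin{equation}\label{ode}
\ddot q_n+(\omega_n^2+\lambda_n)q_n+G_n(q)=0,\qquad \sum_nG_n(q)\phi_n=\epsilon^{-1}f\Big(\epsilon\sum_nq_n\phi_n\Big).
\end{equation}

\emph{The hypothesis on $G$.} Rescale the coordinates so that $\phi_n=\prod\sin n_ix_i$, and use this formula for all $n\in\mathbb Z^d$. The series $U=\sum_{p\in\mathbb Z^d}U_p(\varphi)\ee^{\ii p\cdot x}$, with complex coefficients, form a Banach algebra for the norm $\sum_p\theta_k(p)|U_p|_k$. In this algebra $\sum q_n\phi_n$ has norm $\|q\|_k$. The function $f(u)$ is odd in each $x_i$, so it is again a sine series.

The function $f'(u)$ is even in each $x_i$. For any $U$ with this symmetry,
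\[
U\phi_{n'}=\sum_pU_p\phi_{n'+p}.
\]
Here $\phi_{n'+p}$ is $0$ or $\pm\phi_n$, with $n\in\N$ and $|n-n'|\leq|p|$. So the weighted column sums of the matrix of multiplication by $U$ are at most the norm of $U$. This matrix is symmetric, so the same holds for its rows.

The matrix $G'(q)$ is multiplication by $f'(u)$, and $f(u)=O(u^3)$. Hence, on the ball of radius $\rho$, the norms of $G$ and $G'$ and the Lipschitz constant of $G'$ are $O(\epsilon^2)$, uniformly in $k$ (including $k=*$). Thus \eqref{hypG} holds for small $\epsilon$.

Let $z,\lambda,M,T$ be given by Theorem \ref{kam}. Both $|\omega_n^2-\Lambda_n-V_n^*|$ and $|V_n-V_n^*|$ are at most $C\delta_0^{1/200}$. This is at most $\gamma$ for large $N_0$.

\emph{The torus.} By \eqref{eqF}, the Fourier series of each $(\LL z)_a$ converges absolutely. So $t\mapsto z_a(\varphi+\omega t)$ is $C^1$, and with $q=\pp z$,
\[
-\ii\dot z_{n,\pm}=\pm\omega_nz_{n,\pm}\pm\frac{\lambda_nq_n+G_n(q)}{2\omega_n}.
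\]
Adding these two equations gives $\dot q_n=\ii\omega_n(z_{n,+}-z_{n,-})$. Subtracting them then gives \eqref{ode}.

Since $z$ is even and has real coefficients, $z_{n,-}=\overline{z_{n,+}}$ for real $\varphi$. So $q$ is real, and
\[
q_n^2+\omega_n^{-2}\dot q_n^2=4|z_{n,+}|^2 .
\]
The bounds in (1) now follow from \eqref{concl1}. Because $s>d+2$, the solutions are classical, and $\varphi\mapsto(u,u_t)$ is continuous from the compact group $\mathbb T^\N$ to $H_0^1\times L^2$.

To see that this map is injective, let $z(\varphi)=z(\varphi')$ and put $D=\sup_n\operatorname{dist}(\varphi_n-\varphi_n',2\pi\mathbb Z)$. Then \eqref{concl1} gives
\[
\tfrac2\pi D\leq\sup_n|\ee^{\ii\varphi_n}-\ee^{\ii\varphi_n'}|\leq\delta_0^{1/4}D,
\]
so $D=0$. This proves (1) and (2).

\emph{Linear stability.} In the same coordinates the linearized equation is
\[
\dot\xi=\ii\big(\Omega+P(\varphi+\omega t)\big)\xi ,\qquad P=P(z,\lambda).
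\]
The energy norm is equivalent to $\|\D\xi\|_{\ell^2}$. By Schur's test, the corresponding operator norm of $A(\varphi)$ is at most $\|A\|_*^+$.

For a matrix $A$, write $A^t=\ee^{-\ii t\Omega}A(\varphi+\omega t)\ee^{\ii t\Omega}$. Since $T$ is resonant, $T^t=T(\varphi)$. So \eqref{concl2} says that
\[
\frac{d}{dt}M^t=\ii P^tM^t-\ii M^tT(\varphi).
\]
This holds entry by entry. It therefore holds strongly, since the right side is bounded and strongly continuous. As $T^2=0$, the propagator equals
\[
M(\varphi+\omega t)\,\ee^{\ii t\Omega}\,\big(1+\ii tT(\varphi)\big)\,M(\varphi)^{-1}.
\]
This proves (3). \qed

\section{Measure Estimate and technical lemmas}\label{sec:measure}

\begin{lem}\label{exist}
Let $C_1^{-1}|n|\leq\omega_n^*\leq C_1|n|$ and $s\geq s_0$. If $N_0$ is large in terms of $d,s,C_1$, there is a nonresonant $\omega$ with $0\leq\omega_n-\omega_n^*\leq\delta_0^{1/200}|n|^{-1}$.
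\end{lem}

\begin{proof}
We construct a random $\omega$ that is nonresonant with probability close to one. Put $r_k=\delta_k^{1/110}$ and $\tau_k=r_k^{1.05}$. Then
\[
r_{k+1}=\eta_k,\qquad \eta_k/\tau_k=\tau_k/r_k=\delta_k^{1/2200}.
\]
By \eqref{loss}, any quantity that is $\preceq\eta_k$ at step $k$ is less than $\tau_k/4$. Let
\[
\Gamma_k=\{\nu\in\ZZ:\operatorname{supp}\nu\subset\N_{k+1},\ |\nu|_1\leq N_{k+1}+2\}.
\]

Enumerate $\N$ so that $|n|$ is nondecreasing. Let $m(n)$ be the least integer $m$ with $2^m\geq|n|$. At step $k$, call the mode $n$
\begin{itemize}
\item \emph{inner} if $|n|\leq N_{k+1}$,
\item \emph{outer} if $m(n)>H_k$,
\item \emph{middle} otherwise.
\end{itemize}
For a fixed mode, the outer steps precede the middle ones, and these precede the inner ones. Let $k(n)$ be the first inner step of $n$.

\medskip
\textbf{Step 1. Construction.} Take independent random variables $\xi_{n,k}$, uniform in $[0,1]$, and $t_k$, uniform in $[r_k,2r_k]$. We treat the modes in order. For each mode $n$, with $m=m(n)$, we define a nondecreasing sequence $\omega_n^{(k)}$, $k\geq0$, and let $\omega_n$ be its limit.

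For the modes $j$ earlier than $n$, write $\hat\omega_j=\omega_j^{(k(n))}$. Let $\omega_n^{(0)}$ be the least number $x\in[\omega_n^*,\omega_n^*+2^{-m}r_0]$ such that
\begin{equation}\label{greedy}
|x-\hat\omega_{n'}+\hat\omega\cdot\nu|\geq2^{-m}\tau_k
\end{equation}
for every outer step $k$ of $n$, every $\nu\in\Gamma_k$, and every earlier $n'$ with $|n-n'|\leq H_k$. If there is no such number, put $\omega_n^{(0)}=\omega_n^*$. Then continue as follows.
\begin{itemize}
\item At an outer step, $\omega_n^{(k+1)}=\omega_n^{(k)}$.
\item At a middle step, $\omega_n^{(k+1)}$ is the least point of $2^{-m}t_k\mathbb Z$ that is at least $\omega_n^{(k)}$ and differs from $\omega_{n'}^{(k+1)}$ for all earlier $n'$ with $|n-n'|\leq H_k$.
\item At an inner step, $\omega_n^{(k+1)}=\omega_n^{(k)}+2^{-m}r_k\xi_{n,k}$.
\end{itemize}

The increment at step $k$ is at most $2(2H_k+1)^d2^{-m}r_k$. Summing these bounds gives the stated estimate of $\omega_n-\omega_n^*$. It also gives, at step $k$,
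\begin{equation}\label{tail}
0\leq\omega_n-\omega_n^{(k+1)}\preceq2^{-m(n)}\eta_k\qquad\text{for all }n .
\end{equation}
If $k$ is an outer step of $n$, then $k\leq k(n)-1$, while $2^m\leq2N_{k(n)+1}$. So \eqref{tail} at step $k(n)-1$ shows that, for $n'$ and $\nu$ as in \eqref{greedy},
\begin{equation}\label{hat}
|\omega_{n'}-\hat\omega_{n'}|+|(\omega-\hat\omega)\cdot\nu|\leq2^{-m}\tau_{k(n)-1}/4\leq2^{-m}\tau_k/4 .
\end{equation}

Let $\mathcal A_k$ be the $\sigma$-algebra generated by the variables $t_i,\xi_{j,i}$ with $i<k$. By induction over the modes, $\omega_n^{(k)}$ is measurable with respect to $\mathcal A_{\max\{k,k(n)\}}$. Therefore, for $n\in\N_{k+1}$,
\begin{equation}\label{digits}
\omega_n=\omega_n^{(k)}+2^{-m(n)}\sum_{i\geq k}r_i\xi_{n,i},\qquad \omega_n^{(k)}\text{ is }\mathcal A_k\text{-measurable}.
\end{equation}

\medskip
\textbf{Step 2. The outer modes.} Consider the event that, for all $k$,
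\begin{equation}\label{sep}
|\omega\cdot(\nu-\tilde\nu)|\geq4\cdot2^{-H_k}\qquad\text{for all distinct }\nu,\tilde\nu\in\Gamma_k .
\end{equation}
For each pair, integrate first over one $\xi_{n,k}$ with $\nu_n\neq\tilde\nu_n$, using \eqref{digits}. The probability that \eqref{sep} fails is at most
\[
\sum_k16\,|\Gamma_k|^2\,2^{-H_k}N_{k+1}/r_k .
\]
This tends to $0$ as $N_0\to\infty$, because $|\Gamma_k|\leq(2N_{k+1}^d+1)^{N_{k+1}+2}$ and $H_k=N_{k+1}^2$.

On the event \eqref{sep}, the conditions \eqref{greedy} can be met for every $n$. Indeed, let $k$ be an outer step of $n$. By \eqref{hat} and $m>H_k$, the numbers $\hat\omega\cdot\nu$, $\nu\in\Gamma_k$, are at least $3\cdot2^{-m}$ apart. So, for each $n'$, at most one $\nu$ excludes any point of the interval from which $x$ is chosen. The excluded set thus has measure at most
\[
2^{-m}\sum_k2(2H_k+1)^d\tau_k<2^{-m}r_0 .
\]

\medskip
\textbf{Step 3. The lengths.} Define the symmetric sets
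\begin{align*}
B_k^1&=\{\nu\in\Gamma_k\setminus\{0\}:|\omega^{(k+1)}\cdot\nu|<\tau_k\},\\
B_k^2&=\{\nu\in\Gamma_k:|2^m\omega\cdot\nu-lt_k|<\tau_k\text{ for some integers }0\leq m\leq H_k,\ l\neq0\}.
\end{align*}
By \eqref{digits}, $B_k^1$ is $\mathcal A_{k+1}$-measurable, and
\[
\mathbb P(\nu\in B_k^1\mid\mathcal A_k)\leq4N_{k+1}\tau_k/r_k .
\]

For $B_k^2$ we use a second filtration. Let $\mathcal A_k'$ be generated by \emph{all} the $\xi_{j,i}$ and by the $t_i$ with $i<k$. By \eqref{digits}, $\omega\cdot\nu$ is $\mathcal A_k'$-measurable for $\nu\in\Gamma_k$. So $B_k^2$ is $\mathcal A_{k+1}'$-measurable.

For fixed real $x$ and $l\neq0$, the event $|x-lt_k|<\tau_k$ has probability at most $2\tau_k/(|l|r_k)$. It is empty unless $l$ has the sign of $x$ and $|x|/(3r_k)\leq|l|\leq2|x|/r_k$. The sum of $1/|l|$ over these $l$ is at most $6$. Hence
\[
\mathbb P(\nu\in B_k^2\mid\mathcal A_k')\leq12(H_k+1)\tau_k/r_k .
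\]

By \eqref{loss}, both conditional probabilities are at most $\delta_k^{4\cdot10^{-4}}$. So Lemma \ref{lengths} applies to each of the two families. For large $N_0$, fix an outcome for which \eqref{sep} holds and both sequences of lengths $v_k^1$, $v_k^2$ exist. Put
\[
v_k(\ell)=v_k^1(\ell)+v_k^2(\ell)+(2+2^{-k})|\ell|_1 .
\]
These are lengths satisfying \eqref{vbounds}. Each of the three summands is nonincreasing in $k$.

\medskip
\textbf{Step 4. Proof of \eqref{NR}.} Let $\ell$ and $\nu\neq0$ be as in Definition \ref{nonres}, and suppose that $|n|\,|\omega\cdot\nu|<\eta_k$.

If $|\ell|_1>N_{k+1}$, the third summand drops by at least $2^{-k-1}N_{k+1}\geq\ln(1/\delta_k)$, as required. Otherwise write $\nu=\nu'+\nu''$, where $\nu'\in\Gamma_k$ is the restriction of $\nu$ to $\N_{k+1}$. Then $|\nu''|_1\leq2$. We show that $\nu'\in B_k^1\cup B_k^2$.

\emph{Case 1: $\nu''=0$.} Then $\nu'\neq0$, and $|\omega^{(k+1)}\cdot\nu'|\preceq\eta_k$ by \eqref{tail}. So $\nu'\in B_k^1$.

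In the remaining cases, let $j$ be the last mode in the support of $\nu''$, and let $m=m(j)$. The ratio of $|n|$ and $|n'|$ is at most $1+H_k$. Hence, using \eqref{tail},
\begin{equation}\label{small}
2^m|\omega\cdot\nu|\preceq\eta_k,\qquad 2^m|(\omega-\omega^{(k+1)})\cdot\nu''|\preceq\eta_k .
\end{equation}

\emph{Case 2: $j$ is middle.} Then all modes in the support of $\nu''$ are middle. Their lattices are contained in $2^{-m}t_k\mathbb Z$, so $\omega^{(k+1)}\cdot\nu''$ lies in this lattice. It is not zero: for a difference of two frequencies this holds by construction, and otherwise it holds by positivity. By \eqref{small}, $\nu'\in B_k^2$.

\emph{Case 3: $j$ is outer.} Then $|j|>2^{H_k-1}$. So $\nu$ is of the second type in Definition \ref{nonres}, and $\nu''=-e_a+e_b$.

If $a$ and $b$ have opposite signs, then $|\omega\cdot\nu|\geq\omega_j-CN_{k+1}^2\geq1$. If they have the same sign, then $\nu''=\pm(e_j-e_{j'})$ with $j'$ earlier than $j$. Since $\omega_j^{(k+1)}=\omega_j^{(0)}$, the bounds \eqref{greedy}, \eqref{tail} and \eqref{hat} give $|\omega\cdot\nu|\geq2^{-m}\tau_k/2$. Both conclusions contradict \eqref{small}, so this case does not occur.

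Thus $\nu'\in B_k^i$ for $i=1$ or $i=2$. With $\bar v$ as in Lemma \ref{lengths}, subadditivity gives
\[
v_{k+1}^i(\ell)\leq v_{k+1}^i(\nu')+\bar v(\ell-\nu')\leq v_k^i(\ell)-2\ln(1/\delta_k)+2\bar v(\ell-\nu').
\]
The vector $\ell-\nu'$ is a sum of at most two signed unit vectors with modes in $\N_{k+1}$. So $\ee^{2\bar v(\ell-\nu')}\preceq1$, and \eqref{NR} follows.
\end{proof}

\begin{lem}\label{lengths}
Let $\beta=10^{-4}$ and $\bar v(\ell)=3d\beta^{-1}\sum_n|\ell_n|\ln(2|n|)$. Let $(\mathcal A_k)$ be a filtration. Let $B_k=-B_k\subset\ZZ$ be $\mathcal A_{k+1}$-measurable random sets such that
\[
\mathbb P(\nu\in B_k\mid\mathcal A_k)\leq\delta_k^{4\beta}\qquad\text{for all }\nu\in\ZZ,\ k\geq0.
\]
Then, with probability at least $1-8\sum_k\delta_k^{2\beta}$, there are lengths $\bar v=v_0\geq v_1\geq\cdots$ with
\[
v_{k+1}(\nu)\leq v_k(\nu)-2\ln(1/\delta_k)\qquad\text{for all }\nu\in B_k,\ k\geq0 .
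\]
\end{lem}

\begin{proof}
We define $\mathcal A_k$-measurable lengths $v_k$ recursively, and put $Z_k=\sum_\ell\ee^{-\beta v_k(\ell)}$. The numbers $x_n=(2|n|)^{-3d}$ satisfy $\sum x_n\leq(\frac18\sum_{j\geq1}j^{-3})^d<1/30$. Hence
\[
Z_0=\prod_n\frac{1+x_n}{1-x_n}\leq2 .
\]

Given $v_k$, put
\[
c_k(\nu)=v_k(\nu)-2\ln(1/\delta_k),\qquad \mu_k=\sum_{\nu\in B_k}\ee^{-\beta c_k(\nu)}.
\]
If $\mu_0+\dots+\mu_k>1/2$, stop, and set all later $\mu_i$ equal to $0$. Otherwise $c_k>0$ on $B_k$, and we define
\[
v_{k+1}(\ell)=\inf\Big\{v_k(\nu^0)+\sum_{i=1}^jc_k(\nu^i)\Big\}.
\]
The infimum is over all $j\geq0$ and all decompositions $\ell=\nu^0+\dots+\nu^j$ with $\nu^0\in\ZZ$ and $\nu^1,\dots,\nu^j\in B_k$. Then $v_{k+1}$ is a length, $v_{k+1}\leq v_k$, and $v_{k+1}\leq c_k$ on $B_k$.

Bound $\ee^{-\beta v_{k+1}(\ell)}$ by the sum over all decompositions, and then sum over $\ell$. This gives $Z_{k+1}\leq Z_k/(1-\mu_k)$. So, as long as the recursion runs,
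\[
Z_k\leq\frac{2}{1-\sum_{i<k}\mu_i}\leq4 .
\]
Conditioning on $\mathcal A_k$ now gives $\mathbb E\mu_k\leq4\delta_k^{4\beta}\delta_k^{-2\beta}$. By Markov's inequality, the recursion stops with probability at most $8\sum_k\delta_k^{2\beta}$.
\end{proof}

The last lemma was used in Section 2, and it has the notation of that section.

\begin{lem}\label{shape}
Assume $(\mathrm S_k)$. Let $Z=z^{(k)}+M_k\zeta^{(k+1)}+y$, where $y$ is of level $k+1$ and $\|y\|_{k+1}\leq\delta_{k+1}^{3/2}$. Then:
\begin{enumerate}
\item[(i)] $|Z_a-\mathbf 1_{\N_{k+1}}(n)w_n\ee^{\ii e_a\cdot\varphi}|_*\leq\delta_0^{1/4}w_n$ for all $a$;
\item[(ii)] if $y=0$, then $\sum_a\ee^{|n|/N_{k+1}}w_n^{-1}|Z_a|_k\preceq1$;
\item[(iii)] $\|\partial_nZ-w_n\bt_n\|_*\leq\delta_0^{1/4}w_n$ for all $n\in\N_{k+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $A_i=M_i-M_{i-1}$, $y^{(k+1)}=y$ and $\sigma^{(i)}=\sum_{n\in\N_{k+1}\setminus\N_i}w_n\br_n$. By \eqref{S3},
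\begin{equation}\label{expand}
Z=\sigma^{(-1)}+\sum_{i=1}^kA_i\sigma^{(i)}+\sum_{i=1}^{k+1}y^{(i)} .
\end{equation}
We use two elementary inequalities:
\begin{equation}\label{ratio}
\frac{w_{n'}}{w_n}\leq\Big(1+\frac{|n-n'|}{N_i}\Big)^s\ \text{ for }n'\notin\N_i,\qquad \frac{\delta_i}{w_n}\leq\Big(1+\frac{|n|}{N_i}\Big)^s .
\end{equation}

(i) By \eqref{ratio},
\[
|(A_i\sigma^{(i)})_a|_*\leq\ee\|A_i\|_iw_n,\qquad |y_a^{(i)}|_*\leq\delta_i^{-1}\|y^{(i)}\|_iw_n .
\]
Both are at most $\ee\,\delta_i^{1/2}w_n$. Now sum over $i$.

(ii) Let $i\leq k$ and $n'\in\N_{k+1}\setminus\N_i$. Then \eqref{ratio} gives
\[
\ee^{|n|/N_{k+1}}\frac{w_{n'}}{w_n}\leq\ee\,\theta_i(n-n'),\qquad \frac{\ee^{|n|/N_{k+1}}}{w_n}\leq\frac{\theta_i(n)}{\delta_i}.
\]
Using \eqref{expand} and the column sums of $A_i$, we bound the sum in (ii) by
\[
2\ee\Big(1+\sum_{i=1}^k\|A_i\|_i\Big)\sum_{n'\in\N_{k+1}}\ee^{v_0(e_{n'})}+\sum_{i=1}^k\delta_i^{1/2}\preceq1 .
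\]

(iii) We have $\partial_n\sigma^{(-1)}=w_n\bt_n$. If $n\notin\N_i$, then $A_i$ and $y^{(i)}$ do not depend on $\varphi_n$. So $\partial_ny^{(i)}=0$, and $\partial_n(A_i\sigma^{(i)})=w_nA_i\bt_n$ has norm at most $2\ee\,\delta_i^{1/2}w_n$.

If $n\in\N_i$, then $\sigma^{(i)}$ does not depend on $\varphi_n$, and $\delta_i\leq w_n$. Since $\|\sigma^{(i)}\|_*\leq CN_i^d\delta_i$, we get
\[
\|\partial_n(A_i\sigma^{(i)})\|_*\leq CN_i^d\delta_i^{1/2}w_n,\qquad \|\partial_ny^{(i)}\|_*\leq\delta_i^{1/2}w_n .
\]
Summing over $i$ proves (iii).
\end{proof}

\end{document}
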